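\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[all]{xy}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Cst}{\mathcal{C}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\tp}{tp}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{rem}[defn]{Remark}
\newtheorem{cons}[defn]{Construction}
\newtheorem{exam}[defn]{Example}
\newtheorem{nota}[defn]{Notation}

\theoremstyle{plain}
\newtheorem{Prop}[defn]{Proposition}
\newtheorem{Thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

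\begin{document}

\title[Differential fields and chaotic flows]{Differential fields and Chaotic flows :\\ \footnotesize\mdseries Entropy as an obstruction to solvability in closed form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a chaotic motion of an algebraic vector field has no closed form in the sense of Painlevé, Nishioka and Umemura. Precisely, suppose that a trajectory with compact closure is obtained by solving successively algebraic equations, linear differential equations and first-order algebraic differential equations, and by evaluating abelian functions. Then the flow on its limit set has zero topological entropy. If no non-linear first-order equation is used, every ergodic measure on this set is distal.

The proof combines a specialization theorem for solvable differential equations with a relative form of Jaoui's dynamical criterion of orthogonality to the constants.
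\end{abstract}

\maketitle

1. It is commonly said that a chaotic motion cannot be given by a formula. For discrete time this is false: the orbits of the map $x \mapsto 4x(1-x)$ on $[0,1]$ are the sequences $\sin^2(2^n\theta)$. It is also false for differential equations with switching \cite{CBS}. The question for algebraic differential equations, such as those of Lorenz or of classical mechanics, is part of the folklore of the subject:
\begin{center}
\textit{Can an algebraic differential equation be both chaotic and solvable in closed form?}
\end{center}

In this article, we show that the answer is negative in every dimension. We understand \textit{chaotic} as having positive topological entropy on some compact invariant set. For \textit{closed forms}, we take the class introduced by Painlevé \cite{Pai} to decide whether a differential equation defines new functions. \\

2. Consider towers $\C = F_0 \subset F_1 \subset \cdots \subset F_m$ of differential fields, in which $F_i$ is generated over $F_{i-1}$ by one of the following:
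\begin{itemize}
\item[(a)] a constant, or an element algebraic over $F_{i-1}$;
\item[(b)] a solution of a linear differential equation of any order with coefficients in $F_{i-1}$;
\item[(c)] the abelian functions of a complex abelian variety, evaluated at elements of $F_{i-1}$;
\item[(d)] a solution of an equation $P(y,y') = 0$, where $P$ is a non-zero polynomial over $F_{i-1}$.
\end{itemize}
The operations (a)--(c) produce the \textit{classical functions} of Umemura \cite{Ume}. These include the elementary, Liouvillian, hypergeometric and elliptic functions, and all their compositions. The operation (d), allowed by Painlevé and by Nishioka \cite{Nis}, adds for instance Lambert's function and the inverse of any abelian integral on a curve. We say that a solution of a differential equation is \textit{solvable} if its coordinates lie in such a tower, and \textit{classical} if (d) is not needed. The same words apply to the \textit{general solution} of a vector field on an irreducible variety $X$, that is, to the differential field $\C(X)$.

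\begin{thmx}\label{IntA}
Let $v$ be an algebraic vector field on a smooth irreducible complex variety $X$.
\begin{itemize}
\item[(i)] Let $x : [0,\infty) \longrightarrow X(\C)$ be a solution with relatively compact image. If $x$ is solvable, then the flow on its $\omega$-limit set has zero topological entropy.
\item[(ii)] If the general solution is solvable, then the flow has zero topological entropy on every compact invariant subset of $X(\C)$.
\end{itemize}
In both cases, if the solution is classical, then every ergodic invariant probability measure on the set in question is distal. In particular, it has no non-trivial weakly mixing factor.
\end{thmx}

Time is real in this statement, and real vector fields are covered by complexification. Thus a single horseshoe rules out a solvable general solution, even if it lies in an invariant subvariety of small dimension. This applies to the Lorenz equations, and to the geodesics of \textit{every} algebraic metric on a compact manifold whose fundamental group has exponential growth.

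Two natural enlargements of the class make the theorem false. If second-order equations are allowed in (d), or if one may take the inverse function of a classical function, there are explicit chaotic motions (Section \ref{sharp}). \\

3. Non-solvability has mostly been proved one equation at a time, by algebraic computations \cite{Nis, Ume} or through the Galois groupoid \cite{CW}. We refer to \cite{NP, FJN} for the model-theoretic point of view on these classes of functions. On the dynamical side, Chen and Jiang \cite{CJ} and Liu, Liu and Zhang \cite{LLZ} recently proved that analytic \textit{Liouville integrability} forces the entropy of a geodesic flow to vanish. That hypothesis is of a different nature from ours: a solvable equation need not be Hamiltonian, and may have no first integral.

The closest earlier work, and the source of our method, is due to Jaoui \cite{Jao1, Jao2}. He observed that weak mixing on a compact Zariski-dense set prevents \textit{all the Cartesian powers} of a vector field from having rational first integrals, and that this property means orthogonality to the constants. He applied this to geodesic flows in negative curvature, and later obtained finer results for mixing Anosov flows in dimension three \cite{Jao3}.

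Neither hypothesis of his criterion follows from positive entropy. First, the chaotic set need not be Zariski-dense, and a formula for the general solution may degenerate completely along it. We deal with this by a purely algebraic result. (From now on, ``solvable'' and ``classical'' have the slightly more generous meaning of Definition \ref{solvable}.)

\begin{thmx}\label{IntB}
Let $v$ be an algebraic vector field on an irreducible complex variety $X$. If its general solution is solvable (resp. classical), then so is the general solution of its restriction to any irreducible invariant closed subvariety.
\end{thmx}

Specialization theorems were known for first integrals \cite{Zig}, for non-orthogonality to the constants in smooth families \cite{Jao1} and for the Galois groupoid \cite{CD}. As in the first two of these works, we use leading terms of first integrals. \\

4. Second, a flow of positive entropy need not be weakly mixing on any invariant set, as periodically forced oscillators show. However, every ergodic flow is weakly mixing \textit{relatively to its Pinsker factor}, its largest factor of zero entropy. We therefore replace Cartesian powers by relatively independent joinings, and obtain the following statement, which holds for all algebraic vector fields.

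\begin{thmx}\label{IntC}
Let $v$ be an algebraic vector field on a smooth complex variety, $\mu$ an ergodic invariant probability measure with compact support, and $Z$ the Zariski closure of this support. Then $Z$ is irreducible and invariant. The rational functions on $Z$ that are measurable for the Pinsker factor form a differential subfield $k$, algebraically closed in $\C(Z)$. No differential field $k \subset L \subset \C(Z)^{\alg}$, finitely generated and transcendental over $k$, is almost internal to the constants or of transcendence degree one over $k$.
\end{thmx}

The assertion on internality is the relative form of Jaoui's criterion. The assertion on transcendence degree one needs another argument, since first-order equations are usually orthogonal to the constants. Its principle is that a line cannot be both contracted and expanded, whereas the Pinsker factor is described equally well by stable and by unstable manifolds \cite{LY}.

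We do not know whether the conclusion of distality in Theorem \ref{IntA} extends from classical to solvable equations. \\

5. The first section contains the model theory that we need: we measure internality by a numerical invariant, and we show that a tower may always be found inside the algebraic closure of the field under study. In the second section, we pass to residue fields and prove Theorem \ref{IntB}. The third section deals with invariant measures and contains the proof of Theorem \ref{IntC}. In the last section, we prove Theorem \ref{IntA} and give applications and counterexamples.

\tableofcontents

\section{Solvable differential fields}

All differential fields contain $\C$, on which the derivation $\delta$ vanishes. Such a field is \textit{of finite type} if it is finitely generated over $\C$ as a field. This property passes to differential subfields. We write $C_F$ for the field of constants of $F$.

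We fix a sufficiently saturated differentially closed field $\U$, with field of constants $\Cst$, and we embed differential fields in $\U$ when needed. Recall that the model-theoretic algebraic closure of a differential field $k$ is $k^{\alg}$, and that independence of differential fields over $k$ is algebraic independence. Our reference for stability theory is \cite{GST}.

\subsection{Internality and defect}

\begin{defn}
An extension $k \subset L$ of differential fields of finite type is \textit{almost internal} (to the constants) if there is a small differential field $B \supset k$, independent from $L$ over $k$, such that $L \subset (B\Cst)^{\alg}$.
\end{defn}

The operations (a), (b) and (c) give almost internal extensions. This is clear for (a). For (b), all solutions are constant linear combinations of finitely many of them. For (c), two points of a complex abelian variety with the same logarithmic derivative differ by a constant point. More generally, strongly normal extensions are almost internal. The next definition therefore includes all the towers of the introduction.

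\begin{defn}\label{solvable}
Let $d \geq 0$. A \textit{$d$-step} is an extension of differential fields of finite type which is almost internal or has transcendence degree at most $d$. A \textit{$d$-tower} is a sequence $\C = F_0 \subset \cdots \subset F_m$ of $d$-steps. A differential field is \textit{$d$-solvable} if it embeds over $\C$ in the last term of a $d$-tower. We say \textit{classical} for $0$-solvable and \textit{solvable} for $1$-solvable.
\end{defn}

\begin{nota}
The \textit{defect} of a differential field $F$ of finite type is $\df(F) = \td(F/C_F)$. Since $F$ and $\Cst$ are linearly disjoint over $C_F$, we also have
$$\df(F) = \td(F\Cst/\Cst).$$
Hence the defect is non-decreasing in extensions, and is unchanged by finite extensions. Given $k \subset L$, a \textit{conjugate} of $L$ is its image under a differential $k$-embedding into $\U$.
\end{nota}

The following lemma is a numerical form of the existence of fundamental systems of solutions.

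\begin{lem}\label{defect}
For an extension $k \subset L$ of differential fields of finite type, the following are equivalent:
\begin{itemize}
\item[(i)] The extension is almost internal.
\item[(ii)] There is $N$ such that $\df(L_1 \cdots L_n) \leq N$ for all $n$ and all conjugates $L_1,\ldots,L_n$ of $L$.
\item[(iii)] There is $N$ such that, for every $n$, some conjugates $L_1,\ldots,L_n$ of $L$, independent over $k$, satisfy $\df(L_1\cdots L_n) \leq N$.
\end{itemize}
\end{lem}

\begin{proof}
Assume (i). Write $L = k(a)$ and choose a finite tuple $b$, independent from $a$ over $k$, with $a \in (k(b)\Cst)^{\alg}$. Let $r = \td(L/k)$ and let $b_0,\ldots,b_r$ be independent realisations of $\tp(b/k^{\alg})$.

Let $a'$ realise $\tp(a/k^{\alg})$. Adjoin the tuples $b_j$ and their derivatives to $k$, one after the other. The transcendence degree of $a'$ cannot drop $r+1$ times. So for some $j$, the tuple $a'$ is independent from $b_j$ over $k\langle b_0,\ldots,b_{j-1}\rangle$, and hence over $k$. By stationarity, $(a',b_j)$ and $(a,b)$ have the same type over $k$, so that $a' \in (k(b_j)\Cst)^{\alg}$. The type of $a$ over $k$ has finitely many extensions to $k^{\alg}$, all conjugate over $k$. Consequently, all the conjugates of $L$ lie in one field of finite transcendence degree over $\Cst$. This gives (ii).

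Clearly (ii) implies (iii). Assume (iii) and take $n > N$. The defect cannot increase at each step of $k \subset L_1 \subset L_1L_2 \subset \cdots \subset L_1 \cdots L_n$. Hence $L_j \subset (kL_1\cdots L_{j-1}\Cst)^{\alg}$ for some $j$. So $L_j$, and therefore $L$, is almost internal over $k$.
\end{proof}

\begin{rem}\label{closure}
Condition (ii) shows that the almost internal extensions of $k$ are closed under composita, subextensions and finite extensions. It also shows that if $k \subset L$ is almost internal, then so is $k' \subset k'L$ for every $k' \supset k$ of finite type.
\end{rem}

\subsection{Towers inside the algebraic closure}

A tower containing $\C(X)$ involves auxiliary functions that are not defined on $X$. They may be unbounded along a bounded trajectory, and may have essential singularities in the initial conditions. We eliminate them with the following known result.

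\begin{Thm}\label{dichotomy}
Let $k$ be an algebraically closed differential field and $\tp(b/k)$ a non-algebraic type of finite rank. Assume that $b \in k\langle c\rangle^{\alg}$ for every tuple $c$ from $k\langle b\rangle$ which does not lie in $k$. Then either $\tp(b/k)$ is almost internal to the constants, or some tuple from $k\langle b\rangle^{\alg}$ has a minimal type over $k$.
\end{Thm}

This is \cite[Proposition 2.3]{MP}, combined with the theorem of Hrushovski and Sokolovi\'c that a minimal type which is not locally modular is non-orthogonal to the constants (see \cite{PZ} for a proof).

\begin{Prop}\label{innerstep}
Let $F$ be $d$-solvable, and let $k \subset F^{\alg}$ be a differential field of finite type with $F \not\subset k^{\alg}$. There is a transcendental $d$-step $k \subset L$ with $L \subset F^{\alg}$.
\end{Prop}

\begin{proof}
Among the finite tuples from $F^{\alg}$ that are not algebraic over $k$, choose $b$ of least $U$-rank over $k$. By additivity of finite $U$-rank, $\tp(b/k^{\alg})$ satisfies the hypothesis of Theorem \ref{dichotomy}. In the first case of that theorem, take $L = k\langle b\rangle$.

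In the second case, take $L = k\langle c\rangle$, where $c$ lies in $F^{\alg}$ and has a minimal type over $k^{\alg}$. Let $(F_i)$ be a $d$-tower containing $F$, and let $i \geq 1$ be least with $c \in (kF_i)^{\alg}$. By minimality of its type, $c$ is independent from $kF_{i-1}$ over $k$.

If $\td(F_i/F_{i-1}) \leq d$, then $\td(L/k) = \td(LF_{i-1}/kF_{i-1}) \leq d$. Otherwise $F_{i-1} \subset F_i$ is almost internal, and so is $kF_{i-1} \subset LF_{i-1}$ by Remark \ref{closure}. A field $B$ witnessing this is independent from $L$ over $k$, by transitivity. Hence $k \subset L$ is almost internal.
\end{proof}

\begin{cor}\label{innertower}
If $F$ is $d$-solvable, some finite extension of $F$ is the last term of a $d$-tower.
\end{cor}

\begin{proof}
Starting from $\C$, apply Proposition \ref{innerstep} until $F$ is algebraic over the last term. Then adjoin $F$.
\end{proof}

\section{Specializing solvable differential equations}

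In this section, we prove Theorem \ref{IntB}. We use two standard facts about rings containing $\mathbb{Q}$ and endowed with a derivation. The minimal primes over a differential ideal are differential. The derivation of a noetherian domain preserves its integral closure \cite{Sei}.

\subsection{Invariant prime divisors}

\begin{defn}
Let $F$ be a differential field of finite type. A \textit{prime divisor} of $F$ is a valuation ring $(\mathcal O,\mathfrak m)$ of $F$, containing $\C$, whose residue field $\overline F$ has transcendence degree $\td(F/\C) - 1$ over $\C$. It is \textit{invariant} if $\delta \mathcal O \subset \mathcal O$ and $\delta \mathfrak m \subset \mathfrak m$.
\end{defn}

The prime divisors are exactly the local rings of irreducible hypersurfaces on normal models of $F$ \cite[Chapter VI, \S 14]{ZS}. In particular, they are discrete valuation rings, essentially of finite type over $\C$. In the invariant case, $\overline F$ is a differential field of finite type. For a subfield $k \subset F$, we write $\overline k$ for the residue field of $\mathcal O \cap k$.

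\begin{lem}\label{divisors}
Let $\mathcal O$ be an invariant prime divisor of $F$.
\begin{itemize}
\item[(i)] For a differential subfield $k \subset F$, we have $\td(\overline F/\overline k) \leq \td(F/k)$. The ring $\mathcal O \cap k$ is either $k$ or an invariant prime divisor of $k$.
\item[(ii)] We have $\df(\overline F) \leq \df(F)$.
\item[(iii)] Any extension $\mathcal O'$ of $\mathcal O$ to a finite extension $F'$ of $F$ is an invariant prime divisor.
\end{itemize}
\end{lem}

\begin{proof}
(i) Elements of $\mathcal O$ whose residues are algebraically independent over $\overline k$ are algebraically independent over $k$. This gives the inequality, and hence $\td(\overline k/\C) \geq \td(k/\C) - 1$. If the valuation is non-trivial on $k$, this last inequality is an equality.

(ii) Apply (i) to $k = C_F$, noting that the residue of a constant is a constant.

(iii) We have $\delta\mathfrak m^n \subset \mathfrak m^n$ for all $n$. So $\delta$ extends by continuity to the completion of $F$, and then uniquely to its finite extension, the completion of $F'$. By uniqueness, this induces the given derivation on $F'$. In residue characteristic zero, we can write
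$$\widehat{\mathcal O} = \kappa[[s]], \qquad \widehat{\mathcal O}' = \kappa'[[s']], \qquad (s')^e = us,$$
where $\kappa'$ is finite over $\kappa$ and $u \in \kappa'$ is non-zero. Let $a \in \kappa'$ have minimal polynomial $P$ over $\kappa$, and let $P^\delta$ be obtained by differentiating its coefficients. As $P'(a)$ is a unit, $\delta a = -P^\delta(a)/P'(a)$ belongs to $\widehat{\mathcal O}'$. Moreover $e\,\delta s'/s' = \delta u/u + \delta s/s \in \widehat{\mathcal O}'$. Since $\kappa'$ and $s'$ generate $\widehat{\mathcal O}'$ over $\widehat{\mathcal O}$, the derivation preserves $\widehat{\mathcal O}'$ and its maximal ideal.
\end{proof}

Part (ii) is a form of Ziglin's lemma \cite{Zig}. We extend it to other local rings by blowing up.

\begin{lem}\label{blowup}
Let $(R,\mathfrak m)$ be a local domain, essentially of finite type over $\C$, with a derivation preserving $\mathfrak m$. Let $F$ be its fraction field. If $\mathfrak m \neq 0$, some invariant prime divisor of $F$ dominates $R$. In all cases, $\df(R/\mathfrak m) \leq \df(F)$.
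\end{lem}

\begin{proof}
We may assume $\mathfrak m \neq 0$. Some chart of the blow-up of $\mathfrak m$ meets the exceptional fibre. That is, for some non-zero $g \in \mathfrak m$, the ideal $\mathfrak m R_1 = gR_1$ of $R_1 = R[\mathfrak m/g]$ is proper. For $h \in \mathfrak m$, we have
$$\delta\Big(\frac hg\Big) = \frac{\delta h}{g} - \frac hg \cdot \frac{\delta g}{g} \in R_1.$$
So $R_1$ and its normalization $R_2$ are stable under $\delta$. The ideal $gR_2$ is proper and differential. A minimal prime over it is differential and has height one. The localization of $R_2$ at this prime is the required divisor. Its residue field contains $R/\mathfrak m$, so the inequality follows from Lemma \ref{divisors}(ii).
\end{proof}

\subsection{The specialization theorem}

\begin{Prop}\label{residueinternal}
Let $k \subset L$ be almost internal and let $\mathcal O$ be an invariant prime divisor of $L$. Then $\overline k \subset \overline L$ is almost internal.
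\end{Prop}

\begin{proof}
Let $N$ be given by Lemma \ref{defect}(ii). Put $A = \mathcal O \cap k$, fix $n \geq 1$, and consider the $n$-fold tensor product
$$T = \mathcal O \otimes_A \cdots \otimes_A \mathcal O.$$
It is essentially of finite type over $\C$, and the Leibniz rule defines a derivation on it. The $n$ copies of the maximal ideal of $\mathcal O$ generate a differential ideal $I$, with
$$T/I = \overline L \otimes_{\overline k} \cdots \otimes_{\overline k} \overline L.$$
Let $\mathfrak q$ be a minimal prime over $I$, and $\mathfrak p \subset \mathfrak q$ a minimal prime of $T$. Both are differential, so Lemma \ref{blowup} applies to $R = (T/\mathfrak p)_{\mathfrak q}$.

The ring $\mathcal O$ is flat over the valuation ring $A$, so $T$ is flat over each copy of $\mathcal O$. The non-zero elements of these copies are therefore not zero-divisors, and do not lie in $\mathfrak p$. Hence the fraction field of $R$ is a compositum of $n$ conjugates of $L$ over $k$, and its defect is at most $N$.

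The residue field of $R$ then has defect at most $N$. By minimality of $\mathfrak q$, it is a compositum of $n$ copies of $\overline L$, independent over $\overline k$. As $N$ does not depend on $n$, we conclude by Lemma \ref{defect}(iii).
\end{proof}

A closed subvariety is \textit{invariant} under a vector field if its sheaf of ideals is stable under the corresponding derivation. Theorem \ref{IntB} consists of the cases $d = 0$ and $d = 1$ of the following statement.

\begin{Thm}\label{specialization}
Let $v$ be a vector field on an irreducible complex variety $X$, and $Z \subset X$ an irreducible invariant closed subvariety. If $\C(X)$ is $d$-solvable, then so is $\C(Z)$.
\end{Thm}

\begin{proof}
Assume $Z \neq X$. By Corollary \ref{innertower}, there is a $d$-tower $\C = F_0 \subset \cdots \subset F_m$ with $F_m$ finite over $\C(X)$. By Lemma \ref{blowup} and Lemma \ref{divisors}(iii), some invariant prime divisor of $F_m$ dominates the local ring $\mathcal O_{X,Z}$. Its residue fields form a tower
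$$\C = \overline{F_0} \subset \cdots \subset \overline{F_m}$$
of differential fields of finite type, whose last term contains $\C(Z)$. If the valuation is trivial on $F_i$, the $i$-th step is unchanged. Otherwise, it remains a $d$-step by Lemma \ref{divisors}(i) and Proposition \ref{residueinternal}.
\end{proof}

\section{Invariant measures and their differential fields}

In this section, $v$ is an algebraic vector field on a smooth complex variety $X$. We fix a compact set $\Lambda \subset X(\C)$ which is \textit{invariant}: the solutions starting in $\Lambda$ exist for all real times and remain in $\Lambda$. They define a flow $(\phi_t)_{t \in \R}$ on $\Lambda$. By compactness, they all extend holomorphically to one strip around the real axis. We also fix an ergodic invariant probability measure $\mu$ on $\Lambda$.

\subsection{The Zariski support of an ergodic measure}

\begin{lem}\label{support}
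There is a unique irreducible closed subvariety $Z \subset X$ such that $\mu(Z) = 1$ and every proper closed subvariety of $Z$ is $\mu$-null. It is invariant, and the field of constants of $\C(Z)$ is $\C$.
\end{lem}

\begin{proof}
Let $Z$ be an irreducible closed subvariety of least dimension with $\mu(Z) > 0$. Its proper closed subvarieties are null. By invariance of $\mu$,
$$\mu(Z) = \int_\Lambda \mathrm{Leb}\lbrace t \in [0,1] \mid \phi_t(x) \in Z \rbrace \, d\mu(x).$$
By analyticity, the integrand vanishes unless the whole orbit of $x$ lies in $Z$. The set of such $x$ is invariant and has positive measure, hence full measure. In particular it is Zariski-dense in $Z$, so that $v$ is tangent to $Z$. Uniqueness is clear.

If $a \in \C(Z)$ satisfies $\delta a = 0$, the meromorphic function $t \mapsto a(\phi_t(x))$ is constant for almost every $x$. By ergodicity, $a$ is almost everywhere equal to a complex number. Since proper closed subvarieties are null, $a \in \C$.
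\end{proof}

We call $Z$ the \textit{Zariski support} of $\mu$, and we put $F = \C(Z)$. The field $F$ embeds in the algebra of measurable functions modulo null sets. It generates the whole $\sigma$-algebra, because it separates the points of an affine open subset of $Z$, which has full measure.

\begin{nota}
A \textit{factor} is a complete sub-$\sigma$-algebra $\mathcal A$ invariant under the flow. We denote by $k_{\mathcal A}$ the field of $\mathcal A$-measurable elements of $F$. It is a differential subfield, since $\delta a = \lim_n n(a \circ \phi_{1/n} - a)$ almost everywhere.
\end{nota}

\subsection{Relative weak mixing and internality}

Let $\mu = \int \mu_\omega \, d\omega$ be the disintegration of $\mu$ over a factor $\mathcal A$. The \textit{relative powers} of $\mu$ are the measures
$$\mu_n = \int \mu_\omega^{\otimes n} \, d\omega$$
on $\Lambda^n$. They are invariant under the flow of the product vector field on $X^n$. The flow is \textit{weakly mixing relatively to $\mathcal A$} if $\mu_2$ is ergodic. It is \textit{distal} if it is obtained from the trivial factor by a transfinite sequence of compact (or isometric) extensions and inverse limits.

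\begin{Thm}[Furstenberg--Zimmer -- \cite{Fur, Zim}]\label{FZ}
If the flow is weakly mixing relatively to $\mathcal A$, then all the measures $\mu_n$ are ergodic. Otherwise, some factor is a non-trivial compact extension of $\mathcal A$.
\end{Thm}

\begin{exam}\label{twofactors}
By Theorem \ref{FZ}, the flow is weakly mixing relatively to its largest distal factor $\mathcal D$.

Fix $\tau > 0$ such that $f = \phi_\tau$ is ergodic; only countably many values are excluded. The \textit{Pinsker factor} $\mathcal P$ is the largest $f$-invariant $\sigma$-algebra of zero entropy. It is invariant under the flow, which commutes with $f$. Compact extensions do not increase entropy (see \cite{Gla}), so the flow is also weakly mixing relatively to $\mathcal P$.
\end{exam}

For the trivial factor, the next proposition is the measure-theoretic version of Jaoui's criterion \cite{Jao1}.

\begin{Prop}\label{relative}
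Suppose that the flow is weakly mixing relatively to $\mathcal A$, and put $k = k_{\mathcal A}$. Then $k$ is algebraically closed in $F$, and every almost internal extension of $k$ contained in $F^{\alg}$ is algebraic.
\end{Prop}

\begin{proof}
We first show that an almost internal extension $k \subset L$ with $L \subset F$ is trivial. Let $N$ be given by Lemma \ref{defect}(ii) and take $n > N$.

The measure $\mu_n$ is ergodic, so it has a Zariski support $Z_n \subset Z^n$. Each projection $Z_n \longrightarrow Z$ sends $\mu_n$ to $\mu$, and is therefore dominant. We obtain $n$ differential embeddings of $F$ in $\C(Z_n)$. They agree on $k$, because $\mathcal A$-measurable functions depend only on $\omega$. Let $L_1,\ldots,L_n$ be the images of $L$. By Lemma \ref{support}, the constants of $\C(Z_n)$ are the complex numbers. Hence
$$\td(L_1 \cdots L_n/\C) = \df(L_1\cdots L_n) \leq N < n,$$
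and some $L_j$ is algebraic over $kL_1\cdots L_{j-1}$.

Let $a \in L$. For $\mu_n$-almost every $(x_1,\ldots,x_n)$, the number $a(x_j)$ is then a root of a monic polynomial whose coefficients are measurable functions of $(\omega,x_1,\ldots,x_{j-1})$. Given $\omega$, the point $x_j$ has law $\mu_\omega$ and is independent from $x_1,\ldots,x_{j-1}$. By Fubini's theorem, the law of $a$ under $\mu_\omega$ has finite support, for almost every $\omega$. Consequently
$$\mu_2 \lbrace (x_1,x_2) \mid a(x_1) = a(x_2) \rbrace > 0.$$
By Lemma \ref{support} applied to $\mu_2$, this equality holds identically on $Z_2$. So $a$ is $\mu_\omega$-almost surely constant for almost every $\omega$, which means that $a \in k$. Thus $L = k$.

Finite extensions are almost internal, so $k$ is algebraically closed in $F$. Now let $L \subset F^{\alg}$ be almost internal over $k$. The compositum $L^\ast$ of its finitely many images under $\mathrm{Gal}(F^{\alg}/F)$ is almost internal over $k$. Hence $L^\ast \cap F = k$. The minimal polynomial over $F$ of an element of $L$ has its coefficients in $L^\ast \cap F$. Therefore $L \subset k^{\alg}$.
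\end{proof}

\subsection{Stable manifolds and first-order equations}

We recall the results of smooth ergodic theory that we use. For a diffeomorphism $f$, put
$$W^s(x) = \lbrace y \mid \limsup_{n \to +\infty} \tfrac 1n \log d(f^nx,f^ny) < 0 \rbrace.$$

\begin{Thm}[Pesin, Ledrappier--Strelcyn, Ledrappier--Young -- \cite{Pes, LS, LY}]\label{pesin}
Let $f$ be a $\mathcal C^\infty$ diffeomorphism of a closed manifold and $\mu$ an ergodic invariant probability measure. For $x$ in an invariant set of full measure, $W^s(x)$ is an injectively immersed Euclidean space, whose tangent vectors are contracted exponentially by $df^n$ as $n \to +\infty$. Moreover, there is a measurable partition $\xi$ such that, modulo null sets:
\begin{itemize}
\item[(i)] $\xi(x) \subset W^s(x)$ for almost every $x$;
\item[(ii)] $f\xi$ refines $\xi$, and $\bigvee_{n \geq 0} f^n\xi$ is the partition into points;
\item[(iii)] the sets measurable for all the partitions $f^n\xi$, $n \in \Z$, form the Pinsker $\sigma$-algebra.
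\end{itemize}
\end{Thm}

Zero Lyapunov exponents are allowed here. Assertion (iii) rests on \cite[Theorem B]{LY}.

\begin{rem}\label{holomorphic}
The theorem applies to $f = \phi_\tau$ and to $f^{-1}$. Indeed, multiply the underlying real vector field by a cut-off function equal to $1$ near $\Lambda$, and transfer it to the double of a compact neighbourhood of its support. Since $f$ is holomorphic near $\Lambda$, the graph transform that constructs local stable manifolds preserves holomorphic graphs. So, for $x$ in a set $\Gamma$ of full measure, a neighbourhood of $x$ in $W^s(x)$ is a complex submanifold of $X(\C)$. Countably many such submanifolds cover $W^s(x) \cap \Gamma$.
\end{rem}

\begin{Prop}\label{orderone}
Put $k = k_{\mathcal P}$. There is no differential field $k \subset L \subset F^{\alg}$ of finite type with $\td(L/k) = 1$.
\end{Prop}

Suppose that $L$ is such a field. Its elements are multivalued functions on $Z$, and real trajectories may cross their branch locus. We first lift $f$ by going around the branch points in complex time.

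\begin{cons}\label{lift}
Choose smooth affine models $Y$, $Y'$, $Z'$ of the fields $k$, $L$, $FL$, and a smooth dense open subset $Z^\circ \subset Z$. After shrinking them, we have a commutative diagram
$$\xymatrix{ Z' \ar[r]^{q} \ar[d]_{\sigma} & Y' \ar[d] \\ Z^\circ \ar[r]^{\pi} & Y }$$
in which $\sigma$ is finite étale and the other arrows are smooth. We may also assume that the derivations are regular vector fields. They are compatible with all the arrows. The fibres of $Y' \longrightarrow Y$ are curves.

For $z \in Z'$ and $x = \sigma(z)$, identify $T_zZ'$ with $T_xZ^\circ$, and put
$$V_x = \ker d_x\pi, \qquad H_z = \ker d_zq.$$
Then $H_z$ is a complex hyperplane of $V_x$.

Let $\Lambda^\circ \subset \Lambda \cap Z^\circ$ be an $f$-invariant Borel set of full measure, and $\Lambda' = \sigma^{-1}(\Lambda^\circ)$. For $x \in \Lambda^\circ$, the times $t$ in the strip with $\phi_t(x) \notin Z^\circ$ form a closed discrete set, which contains neither $0$ nor $\tau$. For all small $\epsilon > 0$, this set is avoided by the path
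$$\gamma_\epsilon(s) = \tau s + i\epsilon s(1-s), \qquad 0 \leq s \leq 1.$$
Given $z \in \sigma^{-1}(x)$, lift the curve $s \mapsto \phi_{\gamma_\epsilon(s)}(x)$ to $Z'$, starting at $z$. Its end point $g(z)$ does not depend on the small number $\epsilon$.

This defines a Borel bijection $g$ of $\Lambda'$ with $\sigma \circ g = f \circ \sigma$. It is bijective between fibres, so it preserves the finite measure $\mu'$ obtained by integrating the counting measures of the fibres against $\mu$. The lifted curves are integral curves in complex time, and $q$ and $\pi$ commute with the local flows. Therefore
\begin{equation}\label{tangent}
df(V_x) = V_{f(x)} \quad \text{and} \quad df(H_z) = H_{g(z)}.
\end{equation}
Using the same $\epsilon$ for two points $z, w \in \Lambda'$, and the uniqueness of integral curves on $Y'$, we also get
\begin{equation}\label{fibres}
q(z) = q(w) \iff q(g(z)) = q(g(w)).
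\end{equation}
\end{cons}

\begin{proof}[Proof of Proposition \ref{orderone}]
We shall prove that the finite set $q(\sigma^{-1}(x))$ is a $\mathcal P$-measurable function of $x$. We remove invariant null sets from $\Lambda^\circ$ when needed. In particular, we assume $\Lambda^\circ \subset \Gamma$.

\textit{Step 1: the exponent of a branch.} Fix a Hermitian metric on $X(\C)$. By (\ref{tangent}), $df^n$ induces an isomorphism of lines $V_x/H_z \longrightarrow V_{f^n(x)}/H_{g^n(z)}$. Let $\rho_n(z)$ be its norm, for the quotient metrics. This is a multiplicative cocycle over $g$. The function $\log \rho_1$ is bounded, since $df$ and $df^{-1}$ are bounded on $\Lambda$. By Birkhoff's theorem, the two limits
$$\lambda(z) = \lim_{n \to \pm\infty} \frac 1n \log \rho_n(z)$$
exist and agree $\mu'$-almost everywhere, and we may assume that they do so on all of $\Lambda'$. The function $\lambda$ is $g$-invariant. For $u \in V_x$, we have $\|df^n(u)\| \geq \rho_n(z)\, \mathrm{dist}(u,H_z)$. Hence:
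\begin{equation}\label{contracted}
\text{if } \lambda(z) \geq 0, \text{ every } u \in V_x \text{ contracted exponentially as } n \to +\infty \text{ lies in } H_z.
\end{equation}
Define Borel maps from $\Lambda^\circ$ to the set of finite subsets of $Y'$ by
$$S^+(x) = \lbrace q(z) \mid \sigma(z) = x, \ \lambda(z) \geq 0 \rbrace, \qquad S^-(x) = \lbrace q(z) \mid \sigma(z) = x, \ \lambda(z) \leq 0 \rbrace.$$
By (\ref{fibres}), the partition $\eta$ of $\Lambda^\circ$ into level sets of $S^+$ satisfies $f\eta = \eta$.

\textit{Step 2: $S^+$ takes countably many values on each element of $\xi$.} The map $\pi$ is $\mathcal P$-measurable by definition of $k$. By Theorem \ref{pesin}(iii), we may assume that it takes a constant value $y$ on each set $\xi(x) \cap \Lambda^\circ$.

Intersect the submanifolds of Remark \ref{holomorphic} with $\pi^{-1}(y)$, and stratify the resulting analytic sets. In this way, $\xi(x) \cap \Lambda^\circ$ is covered by countably many complex submanifolds $N \subset \pi^{-1}(y)$, whose tangent vectors are contracted exponentially. For each of them, $q$ restricts to a holomorphic map from $\sigma^{-1}(N)$ to the curve $Y'_y$. By (\ref{contracted}), its differential vanishes at every $z \in \Lambda' \cap \sigma^{-1}(N)$ with $\lambda(z) \geq 0$.

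The locus where this differential vanishes is an analytic set. It has countably many irreducible components, and $q$ is constant on each of them. So the sets $S^+(x')$, for $x' \in \xi(x) \cap \Lambda^\circ$, are finite subsets of one countable set.

\textit{Step 3: $S^+$ is $\mathcal P$-measurable.} We adapt the usual proof that atomic conditional measures on stable leaves are Dirac masses. For $n \in \Z$, let $\mu_x^n$ be the conditional measure of $\mu$ on $(f^n\xi)(x)$, and put
$$p_n(x) = \mu_x^n(\eta(x)).$$
Since $\mu$ and $\eta$ are $f$-invariant, $p_n = p_0 \circ f^{-n}$. All the functions $p_n$ therefore have the same distribution.

By Step 2, $\eta$ induces a countable partition on each element of $\xi$. Apply the martingale convergence theorem on that element to the indicator functions of the pieces. By Theorem \ref{pesin}(ii), we find that $p_n \to 1$ almost everywhere as $n \to +\infty$. Hence $p_n = 1$ almost everywhere, for every $n \in \Z$. So $S^+$ is measurable for every partition $f^n\xi$, and it is $\mathcal P$-measurable by Theorem \ref{pesin}(iii).

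\textit{Step 4: conclusion.} The map $f^{-1}$ has the same Pinsker factor as $f$. Steps 2 and 3, applied to $f^{-1}$ and $g^{-1}$, show that $S^-$ is $\mathcal P$-measurable. So is, therefore, $q(\sigma^{-1}(x)) = S^+(x) \cup S^-(x)$.

Let $c$ be a regular function on $Y'$ and $P$ its minimal polynomial over $F$. For almost every $x$, the specialization of $P$ at $x$ has simple roots, and these are the values of $c$ on $q(\sigma^{-1}(x))$. The coefficients of $P$ are thus $\mathcal P$-measurable, and they belong to $k$. Hence $L$ is algebraic over $k$, a contradiction.
\end{proof}

Theorem \ref{IntC} follows from Lemma \ref{support}, Example \ref{twofactors} and Propositions \ref{relative} and \ref{orderone}.

\section{Proof of the Main Theorem}

\subsection{The main theorem}

\begin{Thm}\label{main}
Let $v$ be an algebraic vector field on a smooth complex variety $X$. Let $X_0 \subset X$ be an irreducible invariant closed subvariety, and $\Lambda \subset X_0(\C)$ a non-empty compact invariant set.
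\begin{itemize}
\item[(i)] If $\C(X_0)$ is solvable, the flow on $\Lambda$ has zero topological entropy.
\item[(ii)] If $\C(X_0)$ is classical, every ergodic invariant probability measure on $\Lambda$ is distal.
\end{itemize}
\end{Thm}

\begin{proof}
Let $\mu$ be an ergodic invariant probability measure on $\Lambda$, with Zariski support $Z \subset X_0$. Put $(d,\mathcal A) = (1,\mathcal P)$ in case (i) and $(d,\mathcal A) = (0,\mathcal D)$ in case (ii). By Theorem \ref{specialization}, the field $F = \C(Z)$ is $d$-solvable.

Let $k = k_{\mathcal A}$. By Proposition \ref{relative}, together with Proposition \ref{orderone} in case (i), there is no transcendental $d$-step over $k$ inside $F^{\alg}$. Proposition \ref{innerstep} then shows that $F$ is algebraic over $k$. As $k$ is algebraically closed in $F$, we get $k = F$. So $\mathcal A$ is the whole $\sigma$-algebra.

In case (ii), this says that $\mu$ is distal. In case (i), it says that $\phi_\tau$ has zero entropy for $\mu$, and so does $\phi_1$ by Abramov's formula. This holds for every ergodic $\mu$, and (i) follows from the variational principle.
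\end{proof}

\begin{proof}[Proof of Theorem \ref{IntA}]
For the general solution, take $X_0 = X$. For a particular solution $x$, let $X_0$ be the Zariski closure of its image. By analyticity, $X_0$ is irreducible and invariant, and composition with $x$ identifies $\C(X_0)$ with the differential field generated by the coordinates of a germ of $x$. The $\omega$-limit set of $x$ is a compact invariant subset of $X_0(\C)$, to which Theorem \ref{main} applies.
\end{proof}

\subsection{Applications}

\begin{cor}
Let $v$ be an algebraic vector field on a smooth irreducible complex variety. Suppose that its restriction to some invariant real submanifold has a hyperbolic periodic orbit with a transverse homoclinic orbit. Then the general solution of $v$ is not solvable.
\end{cor}

Indeed, the Birkhoff--Smale theorem provides a compact invariant set of positive entropy. The corollary covers periodically forced equations, after adding the variable $e^{it}$. It also applies to the total space of a family of vector fields. Thus chaos for one value of the parameters rules out a solvable general solution for indeterminate parameters.

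\begin{cor}
The general solution of the Lorenz equations
$$x' = 10(y-x), \qquad y' = 28x - y - xz, \qquad z' = xy - \tfrac 83 z$$
is not solvable. Neither is any solution whose $\omega$-limit set is the Lorenz attractor.
\end{cor}

\begin{proof}
By Tucker's theorem \cite{Tuc}, these equations have a geometric Lorenz attractor. Such an attractor has positive topological entropy. The real solutions are bounded in positive time, so Theorem \ref{IntA} applies.
\end{proof}

We now turn to the geodesic equations of the pseudo-Riemannian varieties of \cite{Jao2}, that is, of smooth varieties endowed with a non-degenerate algebraic symmetric $2$-form. Here we obtain obstructions that depend only on the topology of the manifold.

\begin{cor}\label{geodesics}
Let $(X,g)$ be an absolutely irreducible smooth pseudo-Riemannian variety over $\R$, and $M$ a compact connected component of $X(\R)$ on which $g$ is positive definite. Suppose that $\pi_1(M)$ has exponential growth, or that $M$ is simply connected and not rationally elliptic. Then the general solution of the geodesic equation of $(X,g)$ is not solvable.
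\end{cor}

\begin{proof}
The unit tangent bundle of $M$ is a compact invariant set. The geodesic flow on it has positive entropy, by Dinaburg's theorem \cite{Din} in the first case, and by the results of Gromov, Yomdin and Paternain \cite[Chapter 5]{Pat} in the second.
\end{proof}

\begin{rem}
On any closed manifold of dimension at least two, the geodesic flow has positive entropy for a $\mathcal C^2$-open and dense set of smooth metrics \cite{Con}. By Jaoui's approximation theorem \cite{Jao2}, algebraic metrics are dense in this set. None of them has a solvable geodesic equation.
\end{rem}

\subsection{Explicit chaotic motions}\label{sharp}

The following examples are built from classical objects. They show that two natural additions to the list (a)--(d) are impossible.

\begin{exam}[Inverse functions]
Let $\lambda$ be the modular function of level two, which is the inverse of a quotient of two hypergeometric functions. For $\gamma \in \mathrm{PSL}_2(\R)$, put $y(t) = \lambda(\gamma \cdot ie^t)$. The chain rule for the Schwarzian derivative gives
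$$\frac{y'''}{y'} - \frac 32 \Big(\frac{y''}{y'}\Big)^2 + \frac{y^2 - y + 1}{2y^2(y-1)^2}\,(y')^2 = -\frac 12.$$
This equation is a regular vector field on the open subset $\lbrace y \neq 0,1,\ y' \neq 0 \rbrace$ of $\C^3$. The map $\gamma \mapsto (y,y',y'')(0)$ induces a continuous equivariant injection of the geodesic flow on $\Gamma(2) \backslash \mathrm{PSL}_2(\R)$ into its flow. This geodesic flow has compact invariant sets of positive entropy, coming from Schottky subgroups of $\Gamma(2)$.
\end{exam}

\begin{exam}[Second-order equations]
Choose a Laurent polynomial $s(z)$ which maps the unit circle to a loop in $\C \setminus \lbrace 0,1 \rbrace$ along which the Legendre family of elliptic curves has hyperbolic monodromy. Let $E$ be the pull-back of this family to $\C^\ast \setminus s^{-1}\lbrace 0,1\rbrace$, and let $X$ be its universal vector extension. The analytic fibres of $X$ are the groups $H_1(E_z,\C)/H_1(E_z,\Z)$, and the locally constant sections are the leaves of an algebraic connection \cite{MM}. Let $v$ be the horizontal lift of $iz\,\partial/\partial z$.

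The tower $\C \subset \C(z) \subset \C(X)$ shows that $\C(X)$ is $2$-solvable. On the other hand, the tori $H_1(E_z,\R)/H_1(E_z,\Z)$, for $|z| = 1$, form a compact invariant set. The flow on this set is the suspension of a hyperbolic toral automorphism, and has positive entropy.
\end{exam}

\end{document}
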